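\documentclass[12pt]{amsart}

\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Cf}{{\mathcal{C}}}
\newcommand{\Df}{{\mathcal{D}}}
\newcommand{\Ef}{{\mathcal{E}}}
\newcommand{\Gf}{{\mathcal{G}}}
\newcommand{\Pf}{{\mathcal{P}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{On Heegaard genus under toroidal gluings and degree-one maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct hyperbolic $3$-manifolds with torus boundary and Heegaard genus $3n-1$ which, when glued to the twisted $I$-bundle over the Klein bottle, yield closed manifolds of genus at most $2n$. This disproves Schirmer's conjecture that $g(M_1\cup_F M_2)\geq \max\{g(M_1),g(M_2)\}-g(F)$ for incompressible $F$, and we show that the conjecture fails for $F$ of every positive genus. The same construction disproves the conjecture that a degree-one map cannot raise Heegaard genus: for every $\varepsilon>0$ there is a degree-one map $M\to N$ of closed hyperbolic $3$-manifolds with $g(N)>(\frac32-\varepsilon)g(M)$.
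\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be the union of $3$-manifolds $M_1$ and $M_2$ along a closed, connected, incompressible surface $F$, and let $g(-)$ denote Heegaard genus. Amalgamation gives $g(M)\leq g(M_1)+g(M_2)-g(F)$, with equality for sufficiently complicated gluings of simple manifolds \cite{Lac}. This paper concerns the opposite extreme: can $M$ have much smaller genus than one of its own pieces?

Schultens \cite{Schu} gave lower bounds for $g(M)$ involving a fraction of $g(M_1)+g(M_2)$, and Schultens and Weidmann \cite{SW} found toroidal gluings with $g(M)=\max\{g(M_1),g(M_2)\}-1$. For a torus $F$, Schirmer \cite{S1} proved that $g(M)\geq g(M_1)-1$ under two hypotheses: some minimal genus Heegaard surface $H$ meets $F$ in essential curves, and the graph dual to $H\cap M_2$ in $M_2$ is a tree. He conjectured \cite[Conjecture 6.3]{S1} that, with no such hypotheses and in every genus,
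\begin{equation}\label{conj}
g(M)\geq \max\{g(M_1),g(M_2)\}-g(F).
\end{equation}

His method is to replace $M_2$ by a solid torus containing an imitation of $H\cap M_2$. He later used it to prove $t(K_1\# K_2)\geq\max\{t(K_1),t(K_2)\}$ for the tunnel numbers of all knots in $S^3$ \cite{S2}. The strongest result of this kind that we know is due to Li \cite{Li2}. If $M_2$ is a knot exterior in a homology sphere, and $N$ is obtained from $M$ by pinching $M_2$ to a solid torus, then $g(M)\geq g(N)$. This is a special case of the old conjecture \cite[Conjecture 1.1]{Li2} that
\begin{equation}\label{deg}
g(M)\geq g(N)\quad\text{whenever there is a degree-one map } M\to N
\end{equation}
between closed orientable $3$-manifolds.

We show that both conjectures are false, by margins that grow linearly with the genus.

\begin{itemize}
\item For every $n\geq2$ there is a gluing along an incompressible torus with $g(M_1)=3n-1$ and $g(M)\leq 2n$. Here $M_1$ is hyperbolic and $M_2$ is the twisted $I$-bundle over the Klein bottle (Theorem \ref{klein}).
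\item For every $h\geq 1$ there are gluings along an incompressible surface of genus $h$ with $g(M_1)\geq 3n-1$ and $g(M)\leq 2n+c_h$, where $c_h$ is independent of $n$ (Theorem \ref{higher}).
\item Pinching the product of a circle and a once-punctured torus to a solid torus can raise the genus by an arbitrarily large amount (Theorem \ref{pinch}). So the homological hypothesis in Li's theorem cannot be dropped.
\item For every $\varepsilon>0$ there is a degree-one map $M\to N$ of closed hyperbolic $3$-manifolds with $g(N)>(\frac32-\varepsilon)g(M)$ (Theorem \ref{hyp}).
\end{itemize}

In the last statement $\pi_1(N)$ has rank at most $g(M)$. We therefore also obtain a new proof of Li's theorem \cite{Li1} that genus can exceed rank by any amount in closed hyperbolic $3$-manifolds, with the ratio approaching $3/2$ or more.

The idea is as follows. The torus $F$ is cut by $H$ into annuli, half of which obstruct the two sides of $H\cap M_1$ from being standard. Each obstructing annulus can be neutralized by joining it, through $M_2$, to a suitable primitive annulus. If $M_2$ is a circle bundle over a surface $\Sigma$, these joins are recorded by disjoint chords in $\Sigma$. We arrange that the required chords fit in a M\"obius band, or in an orientable surface of positive genus, but are far from fitting in a disk. We then show that a Heegaard surface of $M_1$ itself is confined to the chord diagrams of the disk.

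Section 2 collects background, including a distance estimate in the style of Hartshorn \cite{Har} and Scharlemann and Tomova \cite{ST}. Section 3 contains the combinatorics of chord diagrams and builds a manifold $X$, which plays the role of $M_1$. The ordering of annuli used there comes from the primitive hierarchies of \cite{S1} and the ordered annuli of \cite{Li2}. Section 4 estimates $g(X)$. Its sweepout argument adapts Johnson's distinction between spanning and splitting \cite{Joh}, and its count is made with homology modulo many different primes. Section 5 deduces the results above, and Section 6 discusses what remains open.

\section{Preliminaries}

Manifolds are compact and orientable, except that the base $\Sigma$ of a circle bundle may be non-orientable. Surfaces in $3$-manifolds are properly embedded, and spheres do not count as incompressible. We write $Y|F$ for $Y$ cut along $F$. A $3$-manifold is \emph{simple} if it is irreducible and $\partial$-irreducible and has no essential annulus or torus.

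We use three elementary facts about genus. A connected manifold built from one $0$-handle, $m$ $1$-handles, and handles of higher index has genus at most $m$. Hence attaching $2$-handles to a manifold with connected boundary does not raise its genus. Finally, the exterior of a curve lying on a Heegaard surface of genus $m$ has genus at most $m+1$.

\begin{definition}
A simple closed curve in a connected surface $S$ is \emph{trivial} if it bounds a disk, \emph{peripheral} if it is parallel to a component of $\partial S$, and \emph{essential} otherwise. The \emph{curve graph} $\Cf(S)$ has the isotopy classes of essential curves as vertices, with edges joining disjoint curves. Its metric is denoted $d$, and the distance between two sets is the least distance between their members.
\end{definition}

\begin{proposition}\label{curves}
Suppose $\chi(S)\leq -2$ and $S$ is not a four-holed sphere.
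\begin{enumerate}
\item $\Cf(S)$ is connected and has infinite diameter \cite{MM}.
\item If $S$ bounds a handlebody, the distance to the set of meridians is unbounded on $\Cf(S)$ \cite{Hem}.
\item Each orbit of a finite index subgroup of the mapping class group comes within a bounded distance of every vertex.
\end{enumerate}
\end{proposition}

Part (3) holds because such a subgroup has finitely many orbits of vertices. The next statement is \cite[Proposition 3.1 and Corollary 3.2]{Wal}, with the vertical boundary absorbed into the top.

\begin{proposition}\label{wald}
If $S$ is not a sphere, a connected incompressible surface in $S\times[0,1]$ that misses $S\times\{0\}$ is parallel to a subsurface of $(S\times\{1\})\cup(\partial S\times[0,1])$.
\end{proposition}

The following results are needed only for the applications in Section 5.

\begin{proposition}\label{cited}
\begin{enumerate}
\item Let $X$ be hyperbolic with boundary a torus. All but finitely many Dehn fillings $N$ of $X$ are hyperbolic \cite{Thu}, and have the core of the filling isotopic into a minimal genus Heegaard surface \cite{RS} (see also \cite{MR,FP}). For these, $g(N)\geq g(X)-1$.
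\item In a connected $3$-manifold without spherical boundary components, every non-empty properly embedded $1$-manifold is homotopic, relative to its boundary, to one with simple exterior \cite{My}.
\item A Heegaard splitting of genus at least two of a closed $3$-manifold becomes, after one stabilization, a splitting of some knot exterior in which the two meridian sets are at distance at least $3$ \cite{CR}.
\item A compact $3$-manifold with a Heegaard splitting of distance at least $3$ is simple \cite[Theorem 3.1]{Sch}.
\end{enumerate}
\end{proposition}

For a surface $G$, let $\nu(G)$ be the largest number of disjoint, non-trivial, pairwise non-parallel curves in $G$. If $G$ is closed, $\nu(G)$ is at most three times the sum of the genera of its components. If $G$ is connected, $\nu(G)\leq 3|\chi(G)|+1$.

Consider a product $S\times[0,1]\subset Y$ whose levels $S_t=S\times\{t\}$ are properly embedded and separate $Y$ into a lower and an upper side. Let $\Ef_-$ and $\Ef_+$ be non-empty sets of essential curves of $S$. Assume that every non-trivial curve of $S$ that is null-homotopic on the lower side lies in $\Ef_-$, and likewise for the upper side and $\Ef_+$. Let $G\subset Y$ be a surface disjoint from $\partial S\times[0,1]$. Assume it is in general position, so that $t$ is a Morse function on $G\cap(S\times[0,1])$ with distinct critical values, none equal to $0$ or $1$.

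\begin{proposition}\label{levels}
\begin{enumerate}
\item If $t$ is regular and some curve of $G\cap S_t$ is non-trivial in $S_t$ but bounds a disk in $G$, then $G\cap S_t$ contains a curve of $\Ef_-\cup\Ef_+$.
\item Suppose that $G\cap S_0$ misses a curve of $\Ef_-$, that $G\cap S_1$ misses a curve of $\Ef_+$, and that $d(\Ef_-,\Ef_+)>\nu(G)+5$. Then for some regular $t$, no curve of $G\cap S_t$ is essential in $S_t$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), choose such a curve whose disk in $G$ is innermost. The interior of the disk meets $S_t$ only in curves trivial in $S_t$. Capping these off in $S_t$ gives a null-homotopy on one side.

For (2), suppose that the set $\Gf_t$ of classes of essential curves in $G\cap S_t$ is non-empty for every regular $t$. Choose regular values $0=t_0<\dots<t_r=1$ with at most one critical value between neighbors. Since $G$ is two-sided, the curves just below and just above a critical level can be made disjoint in $S$. So any two members of $\Gf_{t_i}\cup\Gf_{t_{i+1}}$ are at distance at most $1$.

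Call $i$ \emph{low} if $d(\Gf_{t_i},\Ef_-)\leq1$ and \emph{high} if $d(\Gf_{t_i},\Ef_+)\leq 1$. Then $0$ is low and $r$ is high. As $d(\Ef_-,\Ef_+)>3$, there are a low $i$ and a high $j\geq i+2$ such that no index between them is low or high. Put $a=t_{i+1}$ and $b=t_{j-1}$. For each $i<l<j$ choose a curve $\alpha_l\subset G\cap S_{t_l}$ essential in $S$. By (1) these curves are non-trivial in $G$, and they form a path from $\Gf_a$ to $\Gf_b$.

Suppose that $\alpha_l\notin\Gf_a\cup\Gf_b$ and that $\alpha_l$ and $\alpha_m$ cobound an annulus $A\subset G$. Consider the component of $A\cap(S\times[a,b])$ containing $\alpha_l$. Its boundary consists of $\alpha_l$, one further curve $\alpha$ parallel to the core of $A$, and curves bounding disks in $A$. By (1) the last curves are trivial in $S_a$ or $S_b$. Thus $\alpha_l$ is homotopic to $\alpha$ in $S\times[a,b]$. This prevents $\alpha$ from lying in $S_a\cup S_b$, so $\alpha=\alpha_m$.

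It follows that the path has at most $\nu(G)$ distinct vertices outside $\Gf_a\cup\Gf_b$. Hence $d(\Gf_a,\Gf_b)\leq\nu(G)+1$ and $d(\Ef_-,\Ef_+)\leq\nu(G)+5$, a contradiction.
\end{proof}

\section{Diagrams and Marked Handlebodies}

Fix positive integers $k$ and $L$ with $n=kL\geq2$. Divide a circle $C$ into consecutive arcs $a_1,\dots,a_{4n}$, with indices taken modulo $4n$, and let $x_i=a_i\cap a_{i+1}$.

\begin{definition}
The arc $a_i$ is \emph{lower} if $i$ is odd and \emph{upper} if $i$ is even. For $1\leq i\leq 2n$, the arc $a_i$ is \emph{bad}, the arc $a_{2n+i}$ is \emph{good}, and both have \emph{type} $\tau(i)=\lceil i/2L\rceil$. Define a bijection $\sigma$ from bad arcs to good arcs by
$$\sigma a_{2L(t-1)+i}=a_{2n+2Lt-i}\quad(1\leq i<2L),\qquad \sigma a_{2Lt}=a_{2n+2Lt},$$
for $1\leq t\leq k$. Order the lower arcs and the upper arcs, respectively, as
$$a_1,\ \sigma a_1,\ a_3,\ \sigma a_3,\ \dots,\ a_{2n-1},\ \sigma a_{2n-1};$$
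$$a_{2n},\ \sigma a_{2n},\ a_{2n-2},\ \sigma a_{2n-2},\ \dots,\ a_2,\ \sigma a_2.$$
\end{definition}

The map $\sigma$ preserves parity and type. So type is non-decreasing along the lower order and non-increasing along the upper order.

\begin{definition}
Let $\Sigma$ be a connected surface with boundary $C$. A \emph{diagram} on $\Sigma$ is a family of $2n$ disjoint arcs, called \emph{chords}, which pair off the points $x_i$ and cut $\Sigma$ into disks, called \emph{regions}. We require that each region contain only lower arcs or only upper arcs of $C$. The \emph{root} of a region is its first arc in the relevant order. The \emph{defect} of the diagram is the number of bad arcs that are not roots.
\end{definition}

Every non-crossing pairing of the $x_i$ defines a diagram on the disk, since it pairs points of opposite parity. We call these \emph{disk diagrams}. There are finitely many.

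\begin{proposition}\label{diagrams}
\begin{enumerate}
\item There is a disk diagram of defect $n-1$ in which each upper region contains a single arc.
\item If $L=1$, there is a diagram of defect $0$ on the M\"obius band.
\item There is a diagram of defect at most $k-1$ on the orientable surface of genus $\lfloor k/2\rfloor$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), cut off each upper arc by a chord. The only bad arcs that are not roots are $a_3,a_5,\dots,a_{2n-1}$.

For (2), view the M\"obius band as an interval bundle whose fibers join $x_i$ to $x_{2n+i}$, and take these fibers as chords. Each region contains exactly two arcs, a bad arc $a$ and $\sigma a$, so its root is $a$.

For (3), identify opposite sides of a regular $2k$-gon by translations, and remove a central disk with boundary $C$. For $1\leq t\leq 2k$, run disjoint arcs from $x_{2L(t-1)},\dots,x_{2Lt-1}$ out to the $t$-th side. There they join, in reverse order, the arcs that reach the opposite side. The region between two consecutive chords crossing a side contains a bad arc $a$ and $\sigma a$, and has root $a$. The other regions are disks around the vertices. They contain only the upper arcs $a_{2Lt}$. Of these, $k$ are bad, and $a_{2n}$ is a root.
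\end{proof}

\begin{proposition}\label{planar}
Every disk diagram has defect at least $n-L$.
\end{proposition}

\begin{proof}
Let $\rho$ be the number of regions with a bad root, so that the defect is $2n-\rho$. For each such region $R$, let $l(R)$ and $r(R)$ be the least and greatest indices of its bad arcs, and place marks at $x_{l(R)-1}$ and $x_{r(R)}$. This puts $2\rho$ marks on the $2n+1$ points $x_0,\dots,x_{2n}$, at most two on each. Let $x_{i_1},\dots,x_{i_c}$ be the doubly marked points, where $0<i_1<\dots<i_c<2n$. It suffices to show that $c\leq 2L$, for then $2\rho\leq 2n+1+2L$ and $\rho\leq n+L$. We may assume $c\geq3$.

If $x_i$ is doubly marked, the regions $R$ and $R'$ beside its chord have bad roots and satisfy $r(R)=i$ and $l(R')=i+1$. If the chord ends at $x_m$, then $a_{m+1}\subset R$ and $a_m\subset R'$. These arcs cannot both be bad, since that would give $m+1\leq i$ and $m\geq i+1$. So the chord $e_q$ from $x_{i_q}$ ends at a point $x_{2n+j_q}$ with $0\leq j_q\leq 2n$. The chords are disjoint, so $j_1>\dots>j_c$.

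Let $U$ be the upper region beside $e_1$, and $D$ the lower region beside $e_c$. The region $U$ contains whichever of $a_{2n+j_1},a_{2n+j_1+1}$ has even index. This is a good arc of type at least $\tau(j_1)$. Since the root of $U$ is bad, $\tau(r(U))\geq\tau(j_1)$. Similarly, $D$ contains a good arc of type at most $\tau(j_c+1)\leq\tau(j_1)$, so $\tau(l(D))\leq\tau(j_1)$.

On the other hand, $U$ lies on the same side of $e_2$ as $e_1$, and $D$ lies on the same side of $e_{c-1}$ as $e_c$. Hence
$$r(U)\leq i_2\leq i_{c-1}<l(D).$$
It follows that $\tau(r(U))=\tau(l(D))$. The $2L$ indices of a given type begin with an odd one and end with an even one, while $r(U)$ is even and $l(D)$ is odd. Therefore $c-2\leq l(D)-r(U)\leq 2L-3$.
\end{proof}

We now build handlebodies whose boundary annuli reflect these orders.

\begin{definition}
A \emph{marked handlebody} is obtained as follows. Let $Y^0$ be a handlebody of genus $n$ and let $S^0=\partial Y^0$. For $j=1,\dots,n$, choose an oriented non-separating curve $\beta_j$ in $S^{j-1}$, and mark an annular neighborhood of it. Take a solid torus $U_j$, and mark an annular neighborhood of an oriented longitude $\gamma_j\subset\partial U_j$. Form $Y^j$ by gluing $U_j$ to $Y^{j-1}$ along a disk $D_j$ that misses all marked annuli. Let $S^j$ be the closure of the complement of the marked annuli in $\partial Y^j$.
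\end{definition}

The surface $S^j$ is connected, with genus $n-j$ and $4j$ boundary components. So $\chi(S^j)=2-2n-2j$, and $S^n$ is planar.

\begin{proposition}\label{marked}
Let $\Pf$ be a finite set of primes. For each $p\in\Pf$ and $2\leq j\leq n$, let $c(p,j)$ name one of $\beta_1,\gamma_1,\dots,\beta_{j-1},\gamma_{j-1}$. There is a marked handlebody with the following properties for every $j\geq1$.
\begin{enumerate}
\item The marked annuli are incompressible in $Y^j$. Up to isotopy, $\partial D_j$ is the only non-trivial curve of $S^j$ that is null-homotopic in $Y^j$.
\item Let $P\subset Y^j$ be a connected incompressible surface whose boundary consists of core curves of marked annuli. Either $P$ is an annulus parallel into a marked annulus, or $\chi(P)\leq 2-2n$.
\item If $j\geq 2$, then $[\beta_j]=[c(p,j)]$ in $H_1(Y^{j-1};\F_p)$ for all $p\in\Pf$.
\end{enumerate}
\end{proposition}

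\begin{proof}
We induct on $j$. Write $Y=Y^{j-1}$ and $S=S^{j-1}$. Let $\Df$ be the set of non-trivial curves of $S$ that are null-homotopic in $Y$. It is the meridian set if $j=1$, and a single essential curve otherwise. In both cases the distance to $\Df$ is unbounded, by Proposition \ref{curves}.

\emph{The choice of $\beta_j$.} Suppose $j\geq2$. Attach $2$-handles to $Y$ along all marked annuli to obtain $\hat Y$. Its boundary $\hat S$ is $S$ capped off, and has positive genus. By duality, $H_1(\hat S;\F_p)\to H_1(\hat Y;\F_p)$ has a non-zero kernel. Lift a non-zero element of the kernel to $v_p\in H_1(S;\F_p)$. Its image in $H_1(Y;\F_p)$ is a combination of the marked curves. After adding classes of components of $\partial S$ to $v_p$, we may assume this image is $[c(p,j)]$.

Let $q$ be the product of the primes in $\Pf$. By the Chinese remainder theorem, some $v\in H_1(S;\Z)$ reduces to every $v_p$. Its image in $H_1(\hat S;\Z)$ is non-zero modulo each $p$, and this lattice has rank at least two. So we can make the image primitive by changing $v$ by $q$ times a class. A primitive class of $\hat S$ is represented by a non-separating curve. Band sums with components of $\partial S$ turn this into a non-separating curve representing $v$, which satisfies (3). If $j=1$, start instead with any non-separating curve.

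The mapping classes acting trivially on $H_1(S;\Z/q)$ form a subgroup of finite index. By Proposition \ref{curves}(3), one of them moves our curve to a curve $\beta_j$ with
$$d(\beta_j,\Df)>6n+5.$$

\emph{Proof of (1).} The distance condition shows that $\beta_j$ is homotopically non-trivial in $Y$, and that $S'=S|\beta_j$ is incompressible in $Y$. The unmarked annulus of $\partial U_j$ is incompressible in $U_j$, and $\pi_1(Y)$ and $\pi_1(U_j)$ inject into $\pi_1(Y^j)$. In particular the marked annuli are incompressible.

By Dehn's lemma it remains to consider a compressing disk $E$ for $S^j$. Isotope it to meet $D_j$ minimally, so that there are no circles of intersection. An outermost arc in $E$ would cut off a disk in $Y$ or $U_j$ whose boundary is trivial in $S'$ or in the unmarked annulus. This gives a bigon between $\partial E$ and $\partial D_j$ in $S^j$, contrary to minimality. So $E$ misses $D_j$, and $\partial E$ bounds a disk in $S'$ or in the unmarked annulus. That disk must contain $D_j$, so $\partial E$ is parallel to $\partial D_j$.

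\emph{Proof of (2).} Isotope $P$ off $D_j$. It has boundary, since it lies in a handlebody. If $P\subset U_j$, it is an annulus parallel into the marked annulus. If $P\subset Y$ and $\partial P$ contains no copy of $\beta_j$, we apply the inductive hypothesis. So suppose that $P\subset Y$, that $\partial P$ contains a copy of $\beta_j$, and that $\chi(P)>2-2n$. Then $\nu(P)\leq 6n$.

Take a collar $S\times[0,2]$ with $S\times\{2\}=S$, so thin that $P$ meets it in vertical annuli. By an isotopy supported near a compressing disk $E$ below $S\times\{0\}$, move $P$ off $E$. Apply Proposition \ref{levels}(2) with $\Ef_-=\Df$ and $\Ef_+=\{\beta_j\}$. We obtain a level $S\times\{t\}$ that meets $P$ only in trivial and peripheral curves. Remove the trivial curves by an isotopy of $P$.

Let $P'$ be a component of $P\cap(S\times[t,2])$ that meets $S\times\{2\}$. It is incompressible in this product, and its boundary curves in $S\times\{t\}$ can be slid onto the vertical boundary. By Proposition \ref{wald}, $P'$ is parallel to a subsurface bounded by copies of $\beta_j$ and peripheral curves. There are two possibilities. If the subsurface is an annulus between two copies of $\beta_j$, then $P=P'$ is parallel into the marked annulus. Otherwise it is a copy of $S'$. No curve of $\partial P'$ bounds a disk in $P$, so in this case $\chi(P)\leq\chi(S')\leq 2-2n$, contrary to assumption.
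\end{proof}

We can now define $X=X(k,L)$. Assign distinct primes $p_\Delta$ to the disk diagrams $\Delta$. Take two marked handlebodies $Y_-$ and $Y_+$. Match the curves $\beta_1,\gamma_1,\dots,\beta_n,\gamma_n$ of $Y_-$, in order, with the lower arcs, and those of $Y_+$ with the upper arcs. The curves $\beta_j$ then correspond to the bad arcs. Write $A_i$ for the marked annulus matched with $a_i$, and $c_i$ for its oriented core. A root precedes the other arcs of its region, so Proposition \ref{marked} lets us choose $Y_\pm$ such that
\begin{equation}\label{crt}
[c_i]=[c_m]\ \text{ in } H_1(Y_\pm;\F_{p_\Delta})
\end{equation}
whenever $a_i$ is bad and $a_m$ is the root of its region in the disk diagram $\Delta$. Let $D_\pm$ be the disk $D_n$ of $Y_\pm$.

Orient $Y_\pm$, and write $\partial A_i=\partial^+A_i-\partial^-A_i$, where both curves are oriented parallel to $c_i$. The unmarked surfaces of $Y_-$ and $Y_+$ are planar with $4n$ boundary components. Identify them with a single surface $S$ by an orientation reversing homeomorphism that matches $\partial^+A_i$ with $\partial^-A_{i+1}$ for all $i$. The mapping classes preserving each boundary component have finite index, so by Proposition \ref{curves} we can arrange that
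\begin{equation}\label{far}
d(\partial D_-,\partial D_+)>18n+5.
\end{equation}
Define
$$X=Y_-\cup(S\times[0,1])\cup Y_+.$$
Its boundary $T$ is a torus, on which the $c_i$ are parallel and coherently oriented. Call their slope $s$. We identify $T$ with $C\times S^1$ so that $A_i$ lies over $a_i$ and $\partial S_{1/2}$ consists of the fibers over the points $x_i$. Note that $\chi(S)=2-4n$.

\section{The Genus of $X$}

The main result of this section is the following.

\begin{theorem}\label{main}
The manifold $X=X(k,L)$ is hyperbolic, and
$$3n-L\leq g(X)\leq 3n-1.$$
\end{theorem}

We begin with upper bounds, both for $X$ and for manifolds obtained from it by gluing.

\begin{proposition}\label{upper}
Suppose $\Sigma$ carries a diagram of defect $\delta$, and let $W$ be a circle bundle over $\Sigma$ with orientable total space. Glue $W$ to $X$ by any bundle isomorphism $\partial W\to T$ covering the identity of $C$. Then $g(X\cup W)\leq 2n+\delta$. If $\delta=0$, the union $H$ of $S_{1/2}$ and the annuli over the chords is a Heegaard surface of genus $2n$. Moreover, $g(X)\leq 3n-1$.
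\end{proposition}

\begin{proof}
The surface $H$ has $\chi(H)=2-4n$ and divides $X\cup W$ into two parts $V_\pm$. The part $V_-$ consists of $Y_-$ and the solid tori over the lower regions, glued along the annuli $A_i$. These annuli are longitudinal in the solid tori.

Build $V_-$ from the handlebody $Y^0$ by going through the lower arcs in order, adding the solid torus of a region when its root is reached. There are four kinds of step.
\begin{itemize}
\item At a bad root, we attach a solid torus along a longitudinal annulus. This does not change the manifold.
\item At a good root, we attach a solid torus, namely the union of $U_j$ and the solid torus of the region, along $D_j$. This adds a $1$-handle.
\item At any other good arc, we attach $U_j$ along its marked annulus, which changes nothing, and then along $D_j$. This adds a $1$-handle.
\item At any other bad arc, we identify two annuli in the boundary. This adds a $1$-handle and a $2$-handle.
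\end{itemize}
The same applies to $V_+$. So $V_\pm$ is a handlebody with $\delta_\pm$ $2$-handles attached, where $\delta_-+\delta_+=\delta$. Since $\chi(V_-)=\chi(H)/2=1-2n$, there are $2n+\delta_-$ $1$-handles in $V_-$. Turning $V_+$ upside down contributes $\delta_+$ more. This proves the first two assertions.

For the last, use the diagram of Proposition \ref{diagrams}(1). Then $W$ is a solid torus, $\delta_-=n-1$, and $V_+\cong Y_+$. The fiber over a point inside the region of the last upper arc is a core of $W$, and is isotopic in $V_+$ to the core of $U_n$. Removing it from $V_+$ leaves a compression body. Thus $X$ is obtained from $V_-$ by adding $2$-handles, and $g(X)\leq 3n-1$.
\end{proof}

The lower bound rests on the following quantity, which is well behaved under compression.

\begin{definition}
For a closed surface $F\subset X$ and a prime $p$, let
$$\kappa_p(F)=-\tfrac12\chi(F)+\dim H_2(X|F;\F_p).$$
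\end{definition}

\begin{proposition}\label{mono}
Surgery of $F$ along a disk does not increase $\kappa_p(F)$. Deleting a sphere that bounds a ball disjoint from the rest of $F$ does not change it.
\end{proposition}

\begin{proof}
Surgery lowers $-\chi(F)/2$ by one. It alters $X|F$ by cutting along a disk, which does not affect $H_2$, and by attaching a $2$-handle, which raises $\dim H_2$ by at most one. Deleting the sphere raises $-\chi(F)/2$ by one. The component of $X|F$ just outside the ball has other boundary, because $X$ is not closed. So filling in the ball lowers $\dim H_2$ by exactly one.
\end{proof}

Fix a graph in the interior of $S$ whose complement is a collar of $\partial S$, and call any isotopic copy of it a \emph{spine}. Any two spines intersect. A family of disjoint curves misses some spine if and only if none of the curves is essential.

Let $X^+$ be $X$ with an external collar $Z=T\times[0,1]$ attached. We call $Y_-$, $Y_+$, $S\times[0,1]$ and $Z$ the \emph{pieces} of $X^+$. Each piece is irreducible, and $s$ is homotopically non-trivial in each.

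Suppose a closed surface in $X$ misses spines of two distinct levels. Then there is a homeomorphism $X\to X^+$ that carries the two spines into $S_0$ and $S_1$ and carries the surface off $S_0\cup S_1$. To see this, isotope the two levels to $S_0$ and $S_1$ and the spines to the fixed spine. Then shrink $X$ away from its boundary until $S_0$ and $S_1$ become thin neighborhoods of the spines.

By Proposition \ref{marked}(1), we may apply Proposition \ref{levels} in $X$ with $\Ef_\pm=\{\partial D_\pm\}$.

\begin{proposition}\label{span}
Let $g=g(X)$. There is a closed surface $F\subset X^+\setminus(S_0\cup S_1)$ that meets a vertical arc of $S\times[0,1]$ an odd number of times and has $\kappa_p(F)\leq g$ for every prime $p$.
\end{proposition}

\begin{proof}
A minimal genus splitting gives a Morse function $f:X\to[0,1]$ with $f^{-1}(1)=T$. It has one minimum, $g$ critical points of index $1$, and $g-1$ of index $2$. Let $u$ be a regular value, with $m_1$ critical points of index $1$ and $m_2$ of index $2$ below it. Then $-\chi(f^{-1}(u))/2=m_1-m_2-1$. The second Betti numbers of $\{f\leq u\}$ and $\{f\geq u\}$ are at most $m_2$ and $1+g-m_1$, over any field. Hence
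$$\kappa_p(f^{-1}(u))\leq g.$$
Also, the genera of the components of $f^{-1}(u)$ sum to at most $g$, and $g<3n$ by Proposition \ref{upper}.

After composing $f$ with an isotopy, we may assume that $D_-\cup D_+$ lies in the interior of a small ball $B=\{f\leq u_0\}$ around the minimum. After a small perturbation, the functions $f_t=f|_{S_t}$ form a generic one-parameter family in the sense of Cerf \cite{Cerf}. So each level set of each $f_t$ contains at most two critical points, each non-degenerate or of birth-death type. Define
$$\lambda(t)=\inf_\Gamma\ \max_\Gamma f_t,\qquad \mu(t)=\sup_\Gamma\ \min_\Gamma f_t,$$
where $\Gamma$ ranges over all spines. These functions are continuous, because $f_t$ varies continuously in the uniform norm. Since any two spines meet, $\mu(t)\leq\lambda(t)<1$.

Suppose that $\lambda(t)<\mu(t')$ for some $t$ and $t'$, and choose a regular value $u$ between these numbers. Then $f^{-1}(u)$ separates a spine of $S_t$ from a spine of $S_{t'}$. Its image in $X^+$ is the required surface. We therefore assume that
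$$\mu(t)\leq u_*:=\min\lambda\quad\text{for all } t,$$
and derive a contradiction. We need two observations.

First, $\mu(t)<\lambda(t)$ for every $t$. Suppose both equal $u$, and take $\eta>0$ small. Each of the level sets $f_t^{-1}(u\pm\eta)$ misses a spine, so neither contains an essential curve. Their union then misses a spine $\Gamma$. As $\Gamma$ meets both a spine in $\{f_t<u+\eta\}$ and a spine in $\{f_t>u-\eta\}$, it lies in $f_t^{-1}[u-\eta,u+\eta]$. By genericity each component of this set has Euler characteristic at least $-2$. But a connected subsurface containing a spine has Euler characteristic at most $\chi(S)\leq-6$. So $\epsilon=\min(\lambda-\mu)$ is positive.

Second, $u_*\geq u_0$. Otherwise the sphere $\partial B$, perturbed into general position, separates a spine of some $S_t$ from $\partial S_t$. It then meets $S_t$ in a peripheral curve and in no essential curve. This contradicts Proposition \ref{levels}(1).

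Choose regular values $u<u_*<u'$ very close to $u_*$. Let $G$ be a small perturbation of $f^{-1}(u)\cup f^{-1}(u')$ into general position. By the second observation, $G$ misses $D_\pm$. Since $\nu(G)\leq 6g\leq 18n$, inequality \eqref{far} and Proposition \ref{levels}(2) provide a spine of some $S_t$ that misses $G$. If $u$, $u'$ and the perturbation were chosen closely enough, then on this spine either $f<u_*$, or $f>u_*$, or $f$ varies by less than $\epsilon$. These alternatives give $\lambda(t)<u_*$, $\mu(t)>u_*$, and $\lambda(t)-\mu(t)<\epsilon$, respectively. All three are impossible.
\end{proof}

\begin{proposition}\label{lower}
$g(X)\geq 3n-L$.
\end{proposition}

\begin{proof}
Among the surfaces $F$ with the properties in Proposition \ref{span}, choose one that meets $T$ transversely in the fewest curves. The moves of Proposition \ref{mono} preserve those properties when performed away from $S_0\cup S_1$, as they preserve the mod $2$ homology class of $F$ in $X^+\setminus(S_0\cup S_1)$.

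No curve of $F\cap T$ is trivial in $T$, since surgery along an innermost disk of $T$ would remove it. So all these curves have slope $s$, and $F$ meets no piece in a disk. Compress $F$ inside the pieces as far as possible and delete the resulting spheres. This does not change $F\cap T$. Now $F$ meets each piece in incompressible surfaces, all of non-positive Euler characteristic.

No component of $F\cap Y_\pm$ or of $F\cap(S\times[0,1])$ is an annulus parallel into $T$. Otherwise an innermost such annulus could be pushed into $Z$, reducing $F\cap T$. By Proposition \ref{wald}, $F\cap(S\times[0,1])$ therefore consists of copies of $S$ isotopic to levels, and their number is odd. By Proposition \ref{marked}(2), every component of $F\cap Y_\pm$ has Euler characteristic at most $2-2n$.

The component of $X^+|F$ containing $\partial X^+$ has disconnected boundary, so its $H_2$ is non-zero. If $F$ meets $Y_-\cup Y_+$, or contains more than one level, then
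$$g(X)\geq\kappa_p(F)\geq(2n-1)+(n-1)+1\geq 3n-L.$$

We may thus assume that $F\cap X=S_{1/2}$. By Proposition \ref{wald}, $F\cap Z$ consists of $2n$ annuli parallel into $T$, and possibly some tori. Each annulus separates $Z$. So the annuli pair off the points $x_i$ without crossings, and define a disk diagram $\Delta$. Let $\delta$ be its defect, and take homology with coefficients in $\F_p$, where $p=p_\Delta$.

The manifold $X^+|F$ is obtained by gluing copies of $Y_-$ and $Y_+$ to $Z|F$ along the annuli $A_i$. The Mayer--Vietoris sequence gives
$$\dim H_2(X^+|F)=\dim H_2(Z|F)+\dim\ker\phi,$$
where
$$\phi:\bigoplus_{i=1}^{4n}H_1(A_i)\longrightarrow H_1(Y_-)\oplus H_1(Y_+)\oplus H_1(Z|F).$$
The first term is at least one, because of the component containing $\partial X^+$.

Let $a_i$ be a bad arc that is not a root, and let $a_m$ be the root of its region. The annuli $A_i$ and $A_m$ are joined in the boundary of $Z|F$ by a chain of annuli. So $[c_i]=\pm[c_m]$ integrally in $Z|F$. The sign is positive, because $c_i$ and $c_m$ represent the same element of infinite order in $H_1(Z;\Z)$. Together with \eqref{crt}, this shows that $[c_i]-[c_m]\in\ker\phi$. These $\delta$ elements are linearly independent. By Proposition \ref{planar},
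$$g(X)\geq\kappa_p(F)\geq(2n-1)+1+\delta\geq 3n-L.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only hyperbolicity remains. Let $G$ be a sphere that bounds no ball, or an incompressible torus. Isotope $G$ off $D_\pm$. By Proposition \ref{levels}(2) it misses a spine of some level, and hence of two nearby levels. So we may regard $G$ as lying in $X^+\setminus(S_0\cup S_1)$.

Surgery along disks in $T$ removes the curves of $G\cap T$ that are trivial in $T$. At each step we retain a sphere that bounds no ball or, if $X$ is irreducible, a torus isotopic to $G$. A sphere cannot meet $T$ in the remaining curves, since $s$ is non-trivial in every piece. It therefore lies in an irreducible piece, which is absurd. So $X$ is irreducible.

If $G$ is a torus meeting $T$, it is cut into incompressible annuli. By Propositions \ref{wald} and \ref{marked}(2), those outside $Z$ are parallel into $T$ and can be pushed into $Z$. So we may assume $G$ lies in one piece. The pieces other than $Z$ are handlebodies, so $G\subset Z$ and $G$ is boundary parallel.

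By Thurston's hyperbolization theorem \cite{Thu}, $X$ is hyperbolic or Seifert fibered. An atoroidal Seifert fibered space with one boundary component fibers over a disk with at most two exceptional fibers, and so has genus at most two. Since $g(X)\geq 3n-L\geq4$, the manifold $X$ is hyperbolic.
\end{proof}

\section{Applications}

We first disprove \eqref{conj} for tori. The inequality fails in the following examples as soon as $n\geq3$.

\begin{theorem}\label{klein}
Let $W$ be the orientable twisted $I$-bundle over the Klein bottle. For every $n\geq2$ there are a hyperbolic $3$-manifold $X$ with torus boundary and a gluing $M=X\cup W$ such that the gluing torus is incompressible,
$$g(X)=3n-1,\qquad\text{and}\qquad g(M)\leq 2n.$$
\end{theorem}

\begin{proof}
Take $X=X(n,1)$, which has genus $3n-1$ by Theorem \ref{main}. The manifold $W$ is a circle bundle over the M\"obius band, so Propositions \ref{diagrams}(2) and \ref{upper} give $g(M)\leq 2n$. Both $X$ and $W$ have incompressible boundary.
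\end{proof}

\begin{theorem}\label{higher}
For every $h\geq1$ there is a constant $c_h$ with the following property. For every $n\geq2$ there is a closed manifold $M=M_1\cup_F M_2$, with $F$ connected and incompressible of genus $h$, such that $g(M_1)\geq 3n-1$ and $g(M)\leq 2n+c_h$.
\end{theorem}

\begin{proof}
We may assume $h\geq2$. Let $A$ be a longitudinal annulus on a solid torus. By Proposition \ref{cited}(2), the solid torus contains $h-1$ disjoint arcs, with endpoints outside $A$, whose exterior $Q$ is simple. Let $Q'$ be a mirror copy of $Q$, and let $\hat Q$ be the union of $Q$ and $Q'$ along the closure of $\partial Q\setminus A$. The manifold $\hat Q$ has torus boundary and depends only on $h$.

Take $X\cup W$ as in Theorem \ref{klein}, and identify $A$ with a neighborhood in $T$ of a component $c$ of $\partial S_{1/2}$. Put $M_1=X\cup_AQ$ and $M_2=W\cup_AQ'$. Each has connected boundary of genus $h$. Each is also $\partial$-irreducible, being a union of two $\partial$-irreducible manifolds along an incompressible annulus. Indeed, a compressing disk meeting $A$ minimally would meet it in spanning arcs, and an outermost subdisk would compress the boundary of one summand.

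Attaching $h-1$ $2$-handles to $M_1$ gives $X$ with a solid torus attached along a longitudinal annulus, which is again $X$. So $g(M_1)\geq 3n-1$. Glue $M_1$ to $M_2$ in the natural way. The result $M$ is the union along a torus of $\hat Q$ and the exterior of $c$ in $X\cup W$. Since $c$ lies on the Heegaard surface of Proposition \ref{upper}, amalgamation gives $g(M)\leq(2n+1)+g(\hat Q)-1$.
\end{proof}

We turn to degree-one maps.

\begin{theorem}\label{pinch}
Let $k\geq2$ and $L\geq1$, and let $\Sigma$ be the orientable surface of genus $\lfloor k/2\rfloor$ with one boundary component. There are a closed irreducible manifold $M=X\cup(\Sigma\times S^1)$, a closed hyperbolic manifold $N$, and a degree-one map $M\to N$ pinching $\Sigma\times S^1$ to a solid torus, such that
$$g(M)\leq 2kL+k-1\qquad\text{and}\qquad g(N)\geq 3kL-L-1.$$
\end{theorem}

\begin{proof}
Let $X=X(k,L)$. The gluings allowed in Proposition \ref{upper} can send $\partial\Sigma\times\{pt\}$ to any of the infinitely many slopes meeting $s$ once. Choose such a slope outside the finite set excluded in Proposition \ref{cited}(1). Use the same gluing to form
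$$M=X\cup(\Sigma\times S^1)\qquad\text{and}\qquad N=X\cup(D^2\times S^1).$$
Then $N$ is hyperbolic, and $g(N)\geq g(X)-1\geq 3kL-L-1$. The bound on $g(M)$ follows from Propositions \ref{diagrams}(3) and \ref{upper}. The manifold $M$ is irreducible, being a union of irreducible manifolds along an incompressible torus.

Take a map $\Sigma\to D^2$ that is the identity on the boundary, multiply it by the identity of $S^1$, and extend by the identity of $X$. The resulting map $M\to N$ has degree one.
\end{proof}

For $k=2$ the base is a once-punctured torus, and the bounds read $g(M)\leq 4L+1$ and $g(N)\geq 5L-1$. Thus \eqref{deg} already fails for $L=3$, with $g(M)\leq13$ and $g(N)\geq14$.

To make the domain hyperbolic we use surgery on a null-homotopic knot, as in Boileau and Wang \cite{BW}, while keeping control of the genus.

\begin{proposition}\label{dominate}
There is a constant $c_0$ such that every closed $3$-manifold $M$ of genus at least two is the image, under a degree-one map, of a closed hyperbolic manifold $M'$ with $g(M')\leq g(M)+c_0$.
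\end{proposition}

\begin{proof}
By Proposition \ref{cited}(2), fix a null-homotopic knot $J$ with simple exterior $E_0$ in a genus two handlebody $V_0$.

By Proposition \ref{cited}(3), $M$ has a splitting $V\cup V'$ of genus $g(M)+1\geq 3$ and a core $K$ of $V$ for which the induced splitting of the exterior of $K$ has distance at least $3$. Enlarge a neighborhood of $K$ to a genus two handlebody in $V$ whose exterior in $V$ is a compression body, and identify it with $V_0$. Every meridian of this compression body is a meridian of the exterior of $K$ in $V$. So the exterior $E_1$ of $V_0$ in $M$ has a splitting of genus $g(M)+1$ and distance at least $3$. By Proposition \ref{cited}(4), $E_1$ is simple.

The exterior $E_0\cup E_1$ of $J$ in $M$ is a union of two simple manifolds along a genus two surface. It is therefore simple, and hyperbolic by \cite{Thu}. By amalgamation its genus is at most $g(M)+g(E_0)-1$. Let $M'$ be a hyperbolic Dehn filling of it; the same bound holds for $g(M')$.

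The inclusion of the exterior of $J$ into $M$ extends over a meridian disk of the filling torus, with image in $V_0$, because $J$ is null-homotopic in $V_0$. It extends over the remaining ball because $\pi_2(V_0)=0$. The resulting map $M'\to M$ is a homeomorphism over the interior of $E_1$, so it has degree one.
\end{proof}

\begin{theorem}\label{hyp}
For every $\varepsilon>0$ there are closed hyperbolic $3$-manifolds $M$ and $N$, with $g(N)$ arbitrarily large, and a degree-one map $M\to N$, such that
$$g(N)>\left(\tfrac32-\varepsilon\right)g(M).$$
For $\varepsilon<3/2$, it follows that $g(N)>(\frac32-\varepsilon)\operatorname{rank}\pi_1(N)$.
\end{theorem}

\begin{proof}
Take $k=L$ in Theorem \ref{pinch}. The domain contains an incompressible torus, so has genus at least two, and we apply Proposition \ref{dominate} to it. Composing the two maps gives a degree-one map of hyperbolic manifolds with $g(M)\leq 2L^2+L-1+c_0$ and $g(N)\geq 3L^2-L-1$. Now let $L$ be large. A degree-one map is surjective on fundamental groups, so $\operatorname{rank}\pi_1(N)\leq g(M)$.
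\end{proof}

\section{Concluding Observations}

The examples show where the earlier positive results use their hypotheses. For the Heegaard surface $H$ constructed in Theorem \ref{klein}, every curve of $H\cap T$ is essential, but the graph dual to $H\cap W$ in $W$ is a cycle of length $2n$ rather than a tree. Likewise, the diagram used in Theorem \ref{pinch} gives non-separating annuli in $\Sigma\times S^1$. A knot exterior in a homology sphere contains no non-separating surface of any slope other than the longitude. The replacement arguments of \cite{S1,S2,Li2} redraw a separating pattern inside a solid torus, and Proposition \ref{planar} measures the cost of doing so for a pattern that does not separate.

By Theorem \ref{main}, $g(X)\leq 3n-1$ for all our manifolds, while every upper bound from Proposition \ref{upper} is at least $2n$. So these estimates cannot produce a ratio above $3/2$. We have not shown that $3/2$ is the largest possible ratio in either problem.

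\begin{question}
What is the least $C$ such that $g(M_1)\leq Cg(M)+O(1)$ for all gluings $M=M_1\cup M_2$ along an incompressible torus? Is $g(N)/g(M)$ bounded over all degree-one maps $M\to N$ of closed hyperbolic $3$-manifolds?
\end{question}

Theorems \ref{klein} and \ref{hyp} show that neither bound can be less than $3/2$. A negative answer to the second question would make the ratio of genus to rank unbounded among closed hyperbolic $3$-manifolds.

\end{document}
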